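\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{mainthm}[thm]{Main Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem*{xrem}{Remark}
\numberwithin{equation}{section}
\def\C{\mathbb C}
\def\Chat{\hat{\mathbb C}}
\def\cA{\mathcal A}
\def\id{\mathrm{id}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Reverse parabolic surgery]{Reverse parabolic surgery and the Goldberg--Milnor conjecture for geometrically infinite rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Goldberg and Milnor conjectured that a parabolic basin can be made attracting by a small perturbation that preserves the topological dynamics on the Julia set. We prove this for every rational map whose parabolic cycle is backward stable. We then show that the cycle is backward stable unless recurrent critical orbits approach it in steps that are arbitrarily small in the Fatou coordinate. In particular, the conjecture holds whenever the closure of the recurrent critical orbits contains no nondegenerate continuum meeting the cycle. No assumption is made on the rest of the dynamics.
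\end{abstract}
\maketitle

\section{Introduction}

Let $f$ be a rational map of degree $d\ge2$ with a parabolic cycle $O$. A small perturbation of $f$ can split $O$ into repelling and attracting cycles. Goldberg and Milnor \cite{GM} conjectured, for polynomials, that one can do this so that the immediate basins of $O$ become attracting and the new map is topologically conjugate to $f$ on the Julia set.

The parabolic surgery of Ha\"issinsky \cite{H1} goes in the opposite direction. Mamayusupov \cite{Mam} used it to pass from postcritically finite Newton maps of polynomials to Newton maps of functions $pe^q$. That surgery rests on an area estimate in the dynamical plane of the attracting map. In the conjecture the attracting map is the unknown, so the estimate is needed in a plane that has not yet been constructed. In this paper we obtain the plane and the estimate together.

Put $B=f^{-1}(O)\setminus O$. A \emph{pullback of order $n$} of an open set $U$ is a connected component of $f^{-n}(U)$.

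\begin{defin}[Backward stability]
The cycle $O$ is \emph{backward stable} if for every $\delta>0$ the set $B$ has a neighborhood all of whose pullbacks have diameter less than $\delta$.
\end{defin}

This is a local form of the notion studied in \cite{Le}. It is stated at $B$ because pullbacks of a neighborhood of $O$ spread over the parabolic basin.

\begin{mainthm}[Reverse parabolic surgery]\label{main}
Let $f$ be a rational map of degree $d\ge2$, and let $O$ be a backward stable parabolic cycle with basin $\cA$. For every $\varepsilon>0$ there are a rational map $g$ of degree $d$ and a homeomorphism $\phi$ of $\Chat$ such that
\begin{enumerate}[(a)]
\item $\phi\circ f=g\circ\phi$ outside the immediate basins of $O$, and $\phi(J(f))=J(g)$;
\item $\phi(O)$ is a repelling cycle of $g$, and $\phi$ maps each cycle of immediate basins of $O$ onto the immediate basin of an attracting cycle of $g$;
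\item $\phi$ is conformal on the interior of $\Chat\setminus\cA$, and $\phi^{-1}$ is a David homeomorphism;
\item $\|\phi-\id\|<\varepsilon$ and $\|g-f\|<\varepsilon$;
\item $g$ is a polynomial if $f$ is.
\end{enumerate}
\end{mainthm}

Backward stability can be verified from the critical orbits. Near $O$ the Julia set lies in the repelling petals, which carry a Fatou coordinate $\omega$ with $\omega\circ f=\omega+1$. Let $y\in J(f)\setminus B$ be close to $B$ and let $0<\gamma\le1$. We write $\Delta(y,\gamma)$ for the disk of radius $\gamma$ about $y$ in the local coordinate $\omega\circ f$, and we call $-\re\omega(f(y))$ the \emph{depth} of $y$. By a \emph{recurrent critical orbit} we mean the orbit of a recurrent critical point in $J(f)$.

\begin{defin}[Creeping]\label{creep}
The critical orbits \emph{jump} at $O$ if there are $\gamma>0$ and arbitrarily small open neighborhoods $U$ of $B$ with the following property: whenever a recurrent critical orbit meets $U$, its first point $y$ in $U$ satisfies $\Delta(y,\gamma)\subset U$. Otherwise they \emph{creep} at $O$.
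\end{defin}

\begin{thm}\label{crit}
If the critical orbits jump at $O$, then $O$ is backward stable.
\end{thm}

Call a point of an orbit a \emph{closest approach} if its depth is defined and exceeds that of every earlier point.

\begin{cor}\label{cor}
The conclusion of Main Theorem~\ref{main} holds in each of the following cases:
\begin{enumerate}[(a)]
\item no recurrent critical orbit accumulates on $O$;
\item more generally, the closure of the union of the recurrent critical orbits contains no nondegenerate continuum that meets $O$;
\item for some $\gamma>0$ and arbitrarily large $x$, no closest approach of a recurrent critical orbit has its depth in $[x,x+\gamma]$.
\end{enumerate}
\end{cor}

The Julia set need not be connected or locally connected, and $f$ may have Cremer points, Siegel disks, Herman rings or infinitely renormalizable parts. Case (c) allows critical orbits that are dense in the Julia set.

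\begin{xrem}
We do not prove the conjecture in full. A counterexample would have to violate both (b) and (c). So the closure of its recurrent critical orbits would contain a continuum through a parabolic point, and the gaps between the depths of their closest approaches would tend to zero. We know of no parabolic cycle that is not backward stable.
\end{xrem}

The conjecture was proved for geometrically finite polynomials with connected Julia set by Ha\"issinsky \cite{H2}, and for geometrically finite rational maps by Cui and Tan \cite{CT} and by Kawahira \cite{K}. Gao, Gao and Peng proved it for rational maps with Cantor Julia set \cite{GGP1} and for their simple parabolic maps \cite{GGP2}, using rigidity theorems. Petersen and Roesch \cite{PR} constructed conjugacies between Julia sets of quadratic polynomials and of quadratic maps with a fixed point of multiplier $1$, except on the main cardioid. Wu and Zhang \cite{WZ} meet the open case of non-locally connected Julia sets in a gluing problem. The geometrically finite maps fall under Corollary~\ref{cor}(a), and the Cantor Julia sets under Corollary~\ref{cor}(b). Our proof uses neither puzzles nor rigidity.

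Several ingredients are borrowed. The local model and the use of David's theory come from Ha\"issinsky; see also \cite[Section 9.3]{BF}. Our nice neighborhoods are built as in Rivera-Letelier \cite{RL}. The induction proving Theorem~\ref{crit} is modeled on Ma\~n\'e's theorem \cite{Man} as proved by Shishikura and Tan \cite{ST}. The main new step is Proposition~\ref{area}, an area estimate that holds in every deformed plane close to the original one. It implies that the deformation is in fact much closer to the identity, and a continuity argument completes the proof.

\emph{Overview of the paper.} In Section~\ref{s2} we study pullbacks near $B$, prove Theorem~\ref{crit}, and construct a nice neighborhood of $B$. Section~\ref{s3} contains the surgery and the area estimate. Section~\ref{s4} proves Main Theorem~\ref{main}.

\emph{Notations.} We write $f^n$ for the $n$th iterate, $z_n=f^n(z)$, $J=J(f)$ and $d_0=d^{2d-2}$. The norm $\|\cdot\|$ is the uniform spherical distance. For a round disk $Q$, the disk $aQ$ has the same center and $a$ times the radius. The letters $c,C$ denote positive constants that may change from line to line. In statements about orbits, $c$ denotes a critical point.

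\section{Dynamical properties of pullbacks near a parabolic cycle}\label{s2}

We use the standard local theory of parabolic points \cite[\S10]{Mi}, \cite{CT}. Put
\[
S_R=\{w:\re w\le R,\ |\im w|\le R\}.
\]
For large $R$ there are disjoint attracting petals, one for each attracting direction at each point of $O$. A Fatou coordinate $w$, with $w\circ f=w+1$, maps each petal conformally onto $\C\setminus S_R$. Let $P$ be the union of these petals. Where $|\im w|>R$, the coordinate $\omega$ of the adjacent repelling petal is also defined, and $w-\omega$ is bounded.

Fix $R_1\gg R$. Let $T$ be the union, over all repelling directions, of the half-strips $\{\re\omega\le-R_1,\ |\im\omega|\le R_1\}$. Then:
\begin{itemize}
\item $P\cup T\cup O$ is a neighborhood of $O$ whose closure misses $B$, and $f(P)\subset P$;
\item the points of $T$ with $|\im\omega|\ge R_1-2$ lie in $P$;
\item $|w-\omega|\le C$ at the points of $P$ within $\omega$-distance $2$ of $T$.
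\end{itemize}
Choose the coordinate on the sphere so that $\infty\in P$. Pullbacks of small neighborhoods of $B$ miss $P$, so they lie in a fixed bounded set. We measure them with the Euclidean metric.

\begin{lem}\label{dist}
Let $h:W\to W'$ be a proper holomorphic map of degree at most $k$ between bounded simply connected domains, and let $\Lambda\ge1$. There is $C=C(k,\Lambda)$ with the following properties.
\begin{enumerate}[(a)]
\item If $H\subset W'$ is a hyperbolic disk of radius $\Lambda$ and $W_*$ is a component of $h^{-1}(H)$, then $W$ contains a round disk of radius $\diam W_*/C$.
\item If $H\subset W'$ is a hyperbolic disk of radius $1/\Lambda$ whose center is within hyperbolic distance $\Lambda$ of $h(z)$, then $h^{-1}(H)$ contains a round disk with center $y$ and radius $r$, where $|y-z|\le Cr$.
\end{enumerate}
\end{lem}

\begin{proof}
Uniformize both domains, sending the center of $H$ to $0$. Then $h$ is a Blaschke product, and $|h(z)|$ is the product of the pseudo-hyperbolic distances from $z$ to its zeros. So if $h(z)$ is within $\Lambda$ of $0$, then $z$ is within bounded hyperbolic distance of a zero. In (a) this bounds the hyperbolic diameter of $W_*$. In (b), the hyperbolic disk of radius $1/\Lambda$ about that zero maps into $H$ by the Schwarz lemma. Koebe's theorem gives the Euclidean statements.
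\end{proof}

\begin{lem}\label{small}
For every $\eta\in(0,1)$ there is $\delta>0$ with the following property. Let $W$ be a connected set, let $z\in W\cap J$, and let $m\ge1$. Suppose that $z$ and $z_m$ are within $\delta$ of $B$, and that $\diam f^k(W)<\delta$ for $0\le k\le m$. Then $W\subset\Delta(z,\eta)$.
\end{lem}

\begin{proof}
We have $z\notin B$, since $z_m\notin O$. So $z_1$ lies deep in $T$, and the orbit moves along $T$ until, at some time $k<m$, we have $-\re\omega(z_k)\in[R_1+2,R_1+3)$. Such points form a relatively compact subset of the repelling charts. Hence, if $\delta$ is small, $f^k(W)$ lies in the $\omega$-disk of radius $\eta$ about $z_k$. The pullback of this disk containing $z$ is $\Delta(z,\eta)$.
\end{proof}

The inverse of $\omega\circ f$ is univalent on the unit disk about $\omega(f(z))$ and omits $B$. By Koebe's theorem,
\begin{equation}\label{koebe}
\diam\Delta(z,\eta)\le\tfrac1{10}\dist(\Delta(z,\eta),B)\qquad\text{for }\eta\le\tfrac1{200}.
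\end{equation}

\begin{lem}\label{nodisk}
For every $\rho>0$ the set $B$ has a neighborhood into which no iterate of $f$ maps a disk of radius $\rho$.
\end{lem}

\begin{proof}
Otherwise a sequence of iterates converges uniformly on some disk to a point $b\in B$. The orders of the iterates tend to infinity, and the disk lies in the Fatou set. By Sullivan's theorem and the classification of Fatou components, every constant limit function is a periodic point. But $b$ is not periodic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{crit}]
Choose $\delta_0>0$ smaller than the distance between any two critical values, and smaller than $\inf_{k\ge1}|f^k(c)-c|$ for each nonrecurrent critical point $c$. We also take it small enough for Lemma~\ref{small} with $\eta=\gamma/100$. A pullback of order one of a simply connected domain of diameter less than $\delta_0$ is then simply connected.

There is an absolute constant $N$ such that, for any disk $Q$, the disk $\frac32Q$ is covered by $N$ disks $Q_i$ with $2Q_i\subset2Q$. Fix any $\delta<\delta_0/(Nd_0)$. Let $U$ be a neighborhood as in Definition~\ref{creep}. We take it so small that its components have diameter less than $\delta$, that it contains no periodic or recurrent critical point and no point of a superattracting cycle, and that it satisfies Lemma~\ref{nodisk} for a small $\rho$ chosen below. We claim:
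\begin{quote}
if $Q$ is a round disk with $2Q\subset U$, then every pullback of $Q$ has diameter at most $\delta$.
\end{quote}
Applying this to small disks about the points of $B$ proves the theorem.

The claim is clear for order $0$. Assume it for all orders less than $n$. Let $W$ be a pullback of $Q$ of order $n$, let $W'\supset W$ be the corresponding pullback of $\frac32Q$, and put $W'_l=f^l(W')$.

Suppose that $l\ge1$ and that $f^{n-l}:W'_l\to\frac32Q$ has degree at most $d_0$. Then $W'_l$ is covered by at most $Nd_0$ pullbacks of the disks $Q_i$, of order less than $n$. So $\diam W'_l<\delta_0$. Descending induction on $l$ now shows the following. As long as no critical point lies in two of the sets $W'_l,\dots,W'_{n-1}$, the domain $W'_l$ is simply connected, the degree of $f^{n-l}$ on it is at most $d_0$, and $\diam W'_l<\delta_0$ if $l\geq1$.

Suppose first that no critical point lies in two of $W'_0,\dots,W'_{n-1}$. By Lemma~\ref{dist}(a), $W'$ contains a disk of radius $\diam W/C$, where $C$ depends only on $d$. This disk is mapped into $U$. With $\rho=\delta/C$ we get $\diam W\le\delta$.

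Otherwise some critical point $c$ lies in $W'_i\cap W'_j$ with $i<j<n$. Take $i$ as large as possible, so that $\diam W'_l<\delta_0$ for all $l>i$. Both $c$ and $f^{j-i}(c)$ lie in $W'_j$, so $c$ is recurrent. Its orbit meets $U$ at time $n-j$. A recurrent critical point in the Fatou set is periodic, so $c\in J$.

Let $y=f^m(c)$ be the first point of this orbit in $U$. Then $1\le m\le n-j$, so $y\in W'_{i+m}$ with $i<i+m<n$. By Lemma~\ref{small}, $W'_{i+m}\subset\Delta(y,\gamma/100)$. By hypothesis $\Delta(y,\gamma)\subset U$. Koebe's theorem gives a round disk $Q^*\supset W'_{i+m}$ with $2Q^*\subset U$. Thus $W$ lies in a pullback of $Q^*$ of order less than $n$, and $\diam W\le\delta$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}, assuming Main Theorem~\ref{main}]
We check that the critical orbits jump. Case (a) is contained in case (b).

In case (b), let $\Omega$ be the closure of the union of $O$ and the recurrent critical orbits. Each point of $O$ is a component of the compact set $\Omega$. So there is a set $\Omega_0\supset O$, open and closed in $\Omega$, whose points outside $O$ lie in $T\cap\{\re\omega<-R_1-2\}$. For some $\gamma>0$, no point of $\Omega\setminus\Omega_0$ is within $\omega$-distance $\gamma$ of $\Omega_0$.

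Let $K_n$ be the set of $y\in\Omega\setminus B$ near $B$ with $y_1,\dots,y_n\in\Omega_0$. Points of $K_n$ have depth at least $n$. Since $f$ is a translation in $\omega$, we have $\Omega\cap\Delta(y,\gamma)\subset K_n$ for $y\in K_n$. Let $U_n$ be the union of these disks $\Delta(y,\gamma)$ and a neighborhood of $B$ so small that it meets $\Omega\setminus B$ only in $K_n$. The sets $U_n$ shrink to $B$ and satisfy Definition~\ref{creep}.

In case (c) we may assume $\gamma\le1$. Let $U$ be the union of the disks $\Delta(y,\gamma)$ over all $y\in J$ of depth greater than $x+\gamma$, together with a neighborhood of $B$ in which all points of $J\setminus B$ have such depth. Every point of $U\cap J\setminus B$ has depth greater than $x$. The first point $y$ of a recurrent critical orbit with depth greater than $x$ is a closest approach, so its depth exceeds $x+\gamma$. It is therefore the first point of the orbit in $U$, and $\Delta(y,\gamma)\subset U$.
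\end{proof}

From now on $O$ is backward stable.

\begin{prop}[Nice neighborhood]\label{nice}
The set $B$ has a neighborhood $V$, a disjoint union of simply connected domains $V_b\ni b$, with the following properties.
\begin{enumerate}[(a)]
\item $V$ misses $P\cup T\cup O$, and $f(V)\subset P\cup T\cup O$.
\item Every pullback of $V$ is simply connected and contains at most one critical value.
\item Every pullback $W$ of $V$ of positive order that meets $V$ is relatively compact in $V$. Moreover, $W\subset\Delta(z,\frac1{200})$ for some $z\in J$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $U_r$ be the $r$-neighborhood of $B$. Choose $r$ so small that $U_r$ satisfies (a) and that its pullbacks are small enough for (b) and for Lemma~\ref{small} with $\eta=\frac1{200}$. Each pullback of $U_r$ contains a preimage of a point of $B$. So Lemma~\ref{small} and \eqref{koebe} apply to every pullback of positive order that meets $U_r$.

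Put $X_n=\bigcup_{k\le n}f^{-k}(U_{r/2})$. We show by induction that the components of $X_n$ meeting $U_{r/2}$ lie in $U_r$. Such a component consists of a disk of $U_{r/2}$ and the components $Y$ of $f^{-1}(X_{n-1})$ that meet it. Given $Y$, let $m\ge1$ be least such that $f^m(Y)$ meets $U_{r/2}$. Then $f^m(Y)$ is a connected subset of $X_{n-m}$, so it lies in $U_r$. Hence $Y$ lies in a pullback of $U_r$ of positive order, and $Y\subset U_r$ by \eqref{koebe}.

Let $V^+$ be the union of the components of $\bigcup_nX_n$ that meet $B$. A pullback of $V^+$ that meets $V^+$ is contained in it. So any two pullbacks of $V^+$ are nested or disjoint. Add to $U_{r/4}$ the maximal pullbacks of $V^+$ of positive order that meet it, and fill the holes of each component. Call the result $V$.

By \eqref{koebe}, $V\subset U_{r/3}\Subset V^+$. A maximal pullback of $V^+$ of positive order that meets $V$ was either added or lies in a hole, so it is contained in $V$. Every pullback of $V$ is relatively compact in a pullback of $V^+$ of the same order. This gives (c).
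\end{proof}

Two pullbacks of $V$ that meet are nested, and the one of larger order is the smaller. A \emph{return domain} is a maximal pullback of positive order contained in $V$. If $Y$ is a return domain of order $r$, then $f^k(Y)\cap V=\emptyset$ for $0<k<r$.

For each $b\in B$ fix a round disk $H_b\Subset V_b\setminus\{b\}$ with $f(H_b)\subset P$. For each critical point $c$ whose orbit meets $V$, let $Y_c$ be the return domain containing the first point of the orbit in $V$. If there is no such return domain, let $Y_c$ be empty. Let $\Gamma$ be the union of the sets $Y_c$ and a small neighborhood of $B$ that misses the disks $H_b$. Then $\Gamma\Subset V$. Also $\Gamma\cap H_b=\emptyset$, since points of $H_b$ never return to $V$.

\begin{lem}\label{degree}
\begin{enumerate}[(a)]
\item Let $Y$ be a pullback of $V$, and let $z_n$ be the first point of an orbit in $Y$. Then $f^n$ has degree at most $d_0$ on the pullback of $Y$ of order $n$ containing $z$.
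\item Let $z_n$ be the first point of an orbit in $\Gamma$. Then $f^n$ has degree at most $d_0$ on the pullback of $V$ of order $n$ containing $z$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $W$ be the pullback and put $W_i=f^i(W)$. It suffices to show that each critical point lies in at most one of $W_0,\dots,W_{n-1}$.

(a) If $W_i$ meets $W_j$ with $i<j\leq n$, then $W_{i+n-j}$ meets $Y$ and hence lies in $Y$. This gives $z_{i+n-j}\in Y$, a contradiction.

(b) Let $c\in W_i$, and let $m\le n-i$ be the first time at which the orbit of $c$ is in $V$. If $m<n-i$, then $W_{i+m}\subset Y_c$, so $z_{i+m}\in\Gamma$. This is a contradiction, so $i=n-m$.
\end{proof}

\section{Parabolic surgery in the reverse direction}\label{s3}

Write $K_\psi$ for the real dilatation of $\psi$. A \emph{David homeomorphism} is an orientation preserving homeomorphism of class $W^{1,1}_{\rm loc}$ for which the spherical area of $\{K_\psi>k\}$ decays exponentially in $k$. Fix three points of the sphere, one of them $\infty$. A homeomorphism is \emph{normalized} if it fixes them.

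\begin{thm}[David \cite{D}, Tukia \cite{Tu}]\label{david}
Let $A,\alpha>0$. Every sequence of normalized quasiconformal homeomorphisms $\psi$ of $\Chat$ satisfying
\begin{equation}\label{dav}
\Area\{K_\psi>k\}\le Ae^{-\alpha k}\qquad(k\ge1)
\end{equation}
has a subsequence that converges uniformly to a David homeomorphism.
\end{thm}

\begin{lem}\label{close}
Given $\alpha,\varepsilon>0$, there is $A>0$ such that every normalized quasiconformal $\psi$ satisfying \eqref{dav} has $\|\psi-\id\|<\varepsilon$.
\end{lem}

\begin{proof}
Take a uniformly convergent sequence $\psi_n$ with constants $A_n\to0$. Let $D$ be a bounded disk on which the $\psi_n$ are uniformly bounded. Since $|\bar\partial\psi_n|^2\le K_{\psi_n}\operatorname{Jac}\psi_n$,
\[
\Big(\int_D|\bar\partial\psi_n|\Big)^2\le\Area\psi_n(D)\int_{D\cap\{K_{\psi_n}>1\}}K_{\psi_n}\longrightarrow0 .
\]
By Weyl's lemma the limit is conformal, so it is the identity.
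\end{proof}

\begin{lem}[The local model]\label{model}
There is a locally quasiconformal homeomorphism $\chi_1:\C\to\C$ such that $\chi_1(u)=e^{-\pi u/2}$ on $S_1$ and $K_{\chi_1}\le C(1+\log^+|\chi_1|)$.
\end{lem}

\begin{proof}
The exponential maps $S_1$ homeomorphically onto $\{\re y\ge0,\ |y|\ge e^{-\pi/2}\}$. For $x\ge2$, take the circular arc centered at $0$ that joins $-x+i$ to $-x-i$ outside $S_1$. Map it onto the left half of the circle $|y|=e^{\pi x/2}$, proportionally to arc length. In logarithmic coordinates on both sides, the radial stretch is comparable to $x$, the angular stretch is comparable to $1$, and the shear is bounded. So the dilatation is at most $Cx$.

On each side there remains a bounded Jordan domain whose boundary is piecewise smooth and has no cusps. The boundary correspondence is bi-Lipschitz, so it extends quasiconformally.
\end{proof}

Let $M$ be a large parameter. \emph{All constants below are independent of $M$ and of the parameter $t$ introduced later.} Put
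\[
\chi(w)=\chi_1(w/M),\qquad \lambda=e^{-\pi/2M},\qquad Z(w)=\frac{2M}{\pi}\bigl(1-\chi(w)\bigr).
\]
The map $Z$ is a homeomorphism of $\C$. The moduli $|Z(w)|$ and $|w|$ are comparable as long as one of them is at most $M$. On $S_M$ the map $Z$ is holomorphic, with $Z'=1-\pi Z/2M$. Moreover,
\begin{equation}\label{dil}
|Z|\ge M/2\quad\text{and}\quad K_\chi\le C\bigl(2+\log|Z|-\log M\bigr)\qquad\text{outside }S_M .
\end{equation}
We regard $\chi$ and $Z$ as functions on each petal, through $w$.

\medskip
\textbf{Topological surgery.} The map $w\mapsto\chi^{-1}(\lambda\chi(w))$ is a homeomorphism of $\C$. It equals $w+1$ on the half-strip $S_M-1$, which contains $S_R$. Let $G$ be given by this formula from each petal to the next, and let $G=f$ outside $P$.

Then $G$ is a branched covering of degree $d$. It differs from $f$ only on the closed set
\[
\Sigma=O\cup\{z\in P: w(z)\notin\operatorname{int}(S_M-1)\},
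\]
which shrinks to $O$ as $M\to\infty$. In particular $\|G-f\|\to0$ as $M\to\infty$.

\medskip
\textbf{Truncated almost complex structures.} For $t>0$ define a Beltrami coefficient $\mu_t$ as follows. On $P\cap\{|Z|<t\}$ it is the coefficient of $\chi$, and on the rest of $P$ it is zero. On $\cA\setminus P$ it is the pullback by the first iterate of $f$ that lands in $P$. Outside $\cA$ it is zero.

Then $\|\mu_t\|_\infty<1$, and
\begin{equation}\label{inv}
f^*\mu_t=\mu_t\qquad\text{outside }\Sigma .
\end{equation}
Indeed, this is the definition outside $P$, and both sides vanish on $P\setminus\Sigma$.

Let $\phi_t$ be the normalized quasiconformal map with coefficient $\mu_t$. It depends continuously on $t$, and it is the identity for $t\le M/2$. By \eqref{inv}, the map $\phi_t\circ f\circ\phi_t^{-1}$ is holomorphic outside $\phi_t(\Sigma)$. In particular, it is holomorphic on the image of every pullback of $V$.

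\medskip
\textbf{Levels.} Define a function $\tau$ on $P\cup T\cup O$ by
\[
\tau=\log|Z(\re\omega)|\ \text{ on }T,\qquad \tau=\log|Z(w)|\ \text{ on }P\setminus T,\qquad\tau=+\infty\ \text{ on }O.
\]
Put $\kappa(s)=e^{-s}+\pi/2M$. The formula for $Z'$ has two consequences. Along $T$, the derivative of $\tau$ with respect to $-\re\omega$ is $\kappa(\tau)$. On $S_M$ we have $|(\log Z)'|\le\kappa(\log|Z|)$, so the jump of $\tau$ across $\partial T$ is at most $C\kappa(\tau)$.

Fix $C_0$ so that the set $\{\tau\ge C_0\}$ is bounded and lies in the interior of $P\cup T\cup O$, and so that the jumps there are at most $\frac1{10}$. Given a neighborhood of $O$, the set $\{\tau\ge j\}$ lies in it as soon as $j$ and $M$ are large.

The explicit formula on $S_M$ shows that $\re Z\le C$ on $S_R$ and on $P\cap T$. Hence in each petal there is a half-plane $\{\re Z>C\}$ that corresponds to a subset of $P\setminus T$.

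The next lemma controls the deformed geometry at all scales near $O$, using only a bound at the largest scale.

\begin{lem}\label{geom}
There are $\varepsilon_0>0$, $j_0$ and $L\ge1$ with the following property. Let $M$ be large and suppose that $\phi=\phi_t$ satisfies $\|\phi-\id\|\le\varepsilon_0$. If $z,z'$ lie near the same point $\beta\in O$, and
\[
j_0\le\tau(z)\le\log t-L-2,\qquad\tau(z')\ge\tau(z)+L,
\]
then $|\phi(z')-\phi(\beta)|\le\frac1{10}|\phi(z)-\phi(\beta)|$.
\end{lem}

\begin{proof}
Put $j=\tau(z)$. Join $z$ to the set $\{\tau\le C_0\}$ by a path $K$ on which $\tau\le j+\frac14$. To do so, move radially in the coordinate $Z$ and, if $T$ is met, continue horizontally in $T$. In the same way, join $z'$ to $\beta$ by a path $K'$ on which $\tau\ge j+L-\frac14$. We bound from below the extremal distance between $\phi(K)$ and $\phi(K')$.

In each repelling direction consider the boxes
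\[
Q_n=\{|\re\omega+R_1+3+n|<2,\ |\im\omega|<R_1+2\},\qquad n\ge0 .
\]
They miss $\Sigma$, and $f^n$ maps $Q_n$ conformally onto a box $Q_0$. Let $\sigma_n$ be the pullback of the spherical metric by the univalent map $\phi\circ f^n\circ\phi^{-1}$ on $\phi(Q_n)$. Its area is at most $4\pi$.

There are only finitely many boxes $Q_0$. So if $\varepsilon_0$ is small, there is $c_0>0$ with the following property: if a path in $Q_n$ has endpoints at $\omega$-distance $1$, then its image under $\phi$ has $\sigma_n$-length at least $c_0$.

Let $\kappa_n$ be the value of $\kappa(\tau)$ at the center of $Q_n$. Let $\rho$ be the sum of the following metrics:
\begin{itemize}
\item $\kappa_n\sigma_n$, for every box $Q_n$ that meets $\{j\le\tau\le j+L\}$;
\item $|dZ/Z|$, transported by $\phi$, on the image of $\{j<\tau<j+L\}\setminus T$.
\end{itemize}
The last metric is conformal because $Z\circ\phi^{-1}$ is holomorphic where $|Z|<t$. The boxes have bounded overlap. Also $\sum\kappa_n^2\le C\sum\kappa_n\le CL$, since in each strip $\sum\kappa_n$ is comparable to the variation of $\tau$. Thus $\rho$ has area at most $CL$.

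A curve from $K$ to $K'$ contains an arc in $\{j<\tau<j+L\}$ along which $\tau$ increases by at least $L-1$. Divide this arc into moves of two kinds.
\begin{itemize}
\item A move starting in $T$ lasts until $\omega$ has changed by $1$. It stays in some box $Q_n$, its image has $\rho$-length at least $c_0\kappa_n$, and it changes $\tau$ by at most $C\kappa_n$.
\item A move starting outside $T$ lasts until $T$ is met. It changes $\tau$ by at most the $\rho$-length of its image, plus one jump, which we charge to the next move.
\end{itemize}
The last move may be incomplete, which causes an error of at most $1$ when $j_0$ and $M$ are large. So the image of the curve has $\rho$-length at least $c(L-2)$. The extremal distance is therefore at least $c(L-2)^2/L$.

For $L$ large, Teichm\"uller's modulus estimate gives
\[
\dist(\phi(K),\phi(K'))\ge10\min\{\diam\phi(K),\diam\phi(K')\}.
\]
The left side is at most $|\phi(z)-\phi(\beta)|$. The path $K$ ends at a definite distance from $O$. So for large $j_0$ and small $\varepsilon_0$ we have $\diam\phi(K)>|\phi(z)-\phi(\beta)|$. The minimum is then attained by $\phi(K')$, which contains $\phi(z')$ and $\phi(\beta)$.
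\end{proof}

The \emph{level} of a point $y\in V$ is $\ell(y)=\tau(f(y))$. We put $\ell=-\infty$ outside $V$. By Proposition~\ref{nice}(c) and the formula for the derivative of $\tau$ along $T$,
\begin{equation}\label{osc}
\begin{gathered}
\text{a pullback of $V$ of positive order either misses $V$,}\\
\text{or lies in $V$ and $\ell$ varies on it by at most $1$.}
\end{gathered}
\end{equation}
Increase $j_0$ so that $\{\ell>j_0\}\subset\Gamma$. Put
\[
E_j=\{z:\ell(z_n)>j\text{ for some }n\ge0\}.
\]

\begin{prop}[The area estimate]\label{area}
If $\varepsilon_0$ is small enough, $M$ is large, and $\phi=\phi_t$ satisfies $\|\phi-\id\|\le\varepsilon_0$, then
\[
\Area\phi\bigl(E_j\cup\{\tau>j\}\bigr)\le Ce^{-cj}\qquad\text{for }j_0\le j\le\log t .
\]
\end{prop}

\begin{proof}
For $\{\tau>j\}$ this follows by iterating Lemma~\ref{geom}. To treat $E_j$, fix $j$ with $j_0\le j\le\log t-4L-2$ and put $j'=j+3L+3$. We prove the following claim.
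\begin{quote}
For every $z\in E_{j'}$ there is a round disk in $\phi(E_{j-1}\setminus E_{j'})$ whose center is within $C$ times its radius of $\phi(z)$.
\end{quote}
Let $n$ be the first time with $\ell(z_n)>j$.

\smallskip
\emph{Case 1: $\ell(z_n)\ge j+3L$.} Let $\beta$ be the point of $O$ near $z_{n+1}$. Choose a petal at $\beta$, and let $p_s$ be its point with $Z=e^s$. Let $D$ be the round disk with center $\phi(\beta)$ and radius $r=|\phi(p_{j+2L})-\phi(\beta)|$.

By Lemma~\ref{geom}, the points $\phi(z_{n+1})$ and $\phi(p_{j+3L})$ lie within $r/10$ of $\phi(\beta)$. The same lemma shows that $\phi^{-1}(D)$ contains no point near $\beta$ with $j\le\tau\le j+1$. Since $\phi^{-1}(D)$ is connected, $\tau>j+1$ on it.

The map $\phi\circ Z^{-1}$ is univalent on $\{e^{j+L}<|Z|<e^{j+4L},\ |\arg Z|<\pi/4\}$, and the images of $e^{j+2L}$ and $e^{j+3L}$ are at distance at least $\frac9{10}r$. By Koebe's theorem there is a round disk $H\subset D$, with center $\phi(p_{j+3L})$ and radius $cr$, such that
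\[
\phi^{-1}(H)\subset P\cap\{|\tau-j-3L|<1\}.
\]

Let $W$ be the pullback of $\phi^{-1}(D)$ of order $n+1$ containing $z$, and put $W_i=f^i(W)$. Then $W_n\subset V$ and $\ell>j+1$ on $W_n$. For $i<n$, the set $W_i$ lies in a pullback of $V$ of positive order, and $\ell(z_i)\le j$. So $\ell\le j+1$ on $W_i$, by \eqref{osc}. Thus $W_i\cap W_n=\emptyset$ for all $i<n$, which forces $W_0,\dots,W_n$ to be pairwise disjoint. These sets are simply connected, and $f^{n+1}$ has degree at most $d_0$ on $W$.

Apply Lemma~\ref{dist}(b) to the holomorphic map $\phi\circ f^{n+1}\circ\phi^{-1}:\phi(W)\to D$ and the disk $H$. We obtain a round disk of the required size and position. Let $y$ be a point whose image under $\phi$ lies in this disk. Its levels before time $n$ are at most $j+1$. Its level at time $n$ lies between $j+1$ and $j+3L+1$. Afterwards its orbit stays in $P$. Hence $y\in E_{j-1}\setminus E_{j'}$.

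\smallskip
\emph{Case 2: $\ell(z_n)<j+3L$.} The orbit of $z$ visits $V$ later, at a level greater than $j'$. So $z_n$ lies in a return domain $Y$, of order $r$ say. By \eqref{osc}, $j-1<\ell<j+3L+1$ on $Y$.

Let $n'\le n$ be the first time with $z_{n'}\in Y$. Let $n''$ be the first time $\ge n'+r$ with $z_{n''}\in\Gamma$. It exists, because the visit at a level greater than $j'$ takes place at a time $\ge n'+r$. Let $z_{n''}\in V_b$, and let $W$ be the pullback of $V_b$ of order $n''$ containing $z$.

We bound the degree of $f^{n''}$ on $W$ in three stages. From time $0$ to $n'$ it is at most $d_0$, by Lemma~\ref{degree}(a) for $Y$. From $n'$ to $n'+r$ it is at most $dd_0$, by Lemma~\ref{degree}(a) applied to the orbit of $z_{n'+1}$. From $n'+r$ to $n''$ it is at most $d_0$, by Lemma~\ref{degree}(b). So the total is at most $dd_0^3$.

The sets $\Gamma\cap V_b$ and $H_b$ are fixed and relatively compact in $V_b$. Hence, if $\varepsilon_0$ is small, $\phi(H_b)$ contains a hyperbolic disk of $\phi(V_b)$ of definite radius, at bounded hyperbolic distance from $\phi(z_{n''})$. Lemma~\ref{dist}(b), applied to $\phi\circ f^{n''}\circ\phi^{-1}:\phi(W)\to\phi(V_b)$, gives a round disk of the required size and position.

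Let $y$ be a point whose image under $\phi$ lies in this disk. Then $y_{n'}\in Y$, so $y\in E_{j-1}$. For $i<n''$ we have $\ell(z_i)\le j+3L+1$. Indeed, $\ell(z_i)\le j$ for $i<n'$, the point $z_{n'}$ lies in $Y$, the next $r-1$ points lie outside $V$, and the remaining ones lie outside $\Gamma$. By \eqref{osc}, $\ell(y_i)<j'$ for $i<n''$. At time $n''$ the orbit of $y$ is in $H_b$, which misses $\Gamma$, and afterwards it stays in $P$. Hence $y\notin E_{j'}$. This proves the claim.

\smallskip
Put $a_j=\Area\phi(E_j)$. The claim and Vitali's covering lemma give
\[
a_{j'}\le C(a_{j-1}-a_{j'}),\qquad\text{that is,}\qquad a_{j+3L+3}\le\frac{C}{C+1}\,a_{j-1}.
\]
The numbers $a_j$ are uniformly bounded and decrease with $j$. The proposition follows.
\end{proof}

\section{Proof of Main Theorem~\ref{main}}\label{s4}

\begin{proof}[Proof of Main Theorem~\ref{main}]
\emph{A uniform bound.} Suppose that $\|\phi_t-\id\|\le\varepsilon_0$. Let $k\ge1$, and let $z$ be a point where the dilatation of $\mu_t$ exceeds $k$. The first point $x$ of its orbit in $P$ has $w(x)\notin S_M$. By \eqref{dil},
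\[
j:=\log M-2+k/C<\tau(x)<\log t .
\]
Suppose $x\ne z$. The preimage of $x$ near $O$ lies in $P$, so the point preceding $x$ on the orbit lies near $B$. For large $M$ it lies in $V$, and then $z\in E_j$. In all cases $z\in E_j\cup\{\tau>j\}$.

The dilatation of $\phi_t^{-1}$ at $\phi_t(z)$ equals that of $\phi_t$ at $z$ almost everywhere. Proposition~\ref{area} therefore gives
\begin{equation}\label{final}
\Area\{K_{\phi_t^{-1}}>k\}\le CM^{-c}e^{-\alpha k}\qquad(k\ge1),
\end{equation}
where $C,c,\alpha>0$ are independent of $M$ and $t$.

Fix any $\varepsilon_1<\varepsilon_0$. By Lemma~\ref{close}, for all large $M$ and all $t$,
\[
\|\phi_t-\id\|\le\varepsilon_0\quad\Longrightarrow\quad\|\phi_t-\id\|=\|\phi_t^{-1}-\id\|<\varepsilon_1 .
\]
Since $\phi_t$ is continuous in $t$ and is the identity for small $t$, we have $\|\phi_t-\id\|<\varepsilon_1$ for every $t$. Hence \eqref{final} holds for every $t$.

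By Theorem~\ref{david}, along some sequence $t\to\infty$ the maps $\phi_t^{-1}$ converge uniformly to a David homeomorphism $\phi^{-1}$. Then $\phi_t\to\phi$ uniformly as well, and $\|\phi-\id\|\le\varepsilon_1$. Define
\[
g=\phi\circ G\circ\phi^{-1}.
\]

\emph{The map $g$ is rational.} Outside $\phi(\Sigma)$ it is a locally uniform limit of the holomorphic maps $\phi_t\circ f\circ\phi_t^{-1}$. On each petal, $\phi_t\circ\chi^{-1}$ is holomorphic where $|Z|<t$, so $\phi\circ\chi^{-1}$ is a holomorphic chart. In these charts $g$ is multiplication by $\lambda$. Thus $g$ is continuous, and holomorphic outside the finite set $\phi(O)$. It is therefore a rational map, of degree $d$.

\emph{Attracting cycles.} The points of the petals with $\chi=0$ give one attracting cycle of $g$ for each cycle of petals. These cycles attract all of $\phi(P)$. Since $G=f$ outside $P$, they attract all of $\phi(\cA)$.

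\emph{The Julia set.} We have $\phi\circ f=g\circ\phi$ outside $P$. Orbits of Fatou components outside $\cA$ never meet $P$, so $\phi$ maps these components into the Fatou set of $g$. If $z\in J$, then the $g$-orbit of $\phi(z)$ stays in $\phi(J)$, while $\phi(z)$ is a limit of points of $\phi(\cA)$. So $\phi(z)\in J(g)$. This proves (a). It also shows that $\phi$ maps Fatou components onto Fatou components, which gives the statement about immediate basins in (b).

\emph{The repelling cycle.} Near $O$, the local inverse of $G$ divides $\chi$ by $\lambda$ on $P$, and subtracts $1$ from $\omega$ on $T$. Its iterates therefore converge uniformly to $O$ on a neighborhood of $O$. By the Schwarz lemma, $\phi(O)$ is a repelling cycle of $g$. This completes (b).

\emph{The remaining assertions.} Each $\phi_t$ is conformal on the interior of $\Chat\setminus\cA$, which gives (c). Since $\|G-f\|\to0$ as $M\to\infty$, we obtain (d) by taking $\varepsilon_1$ small and $M$ large.

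Finally, suppose that $f$ is a polynomial in some coordinate, and let $e$ be the point at infinity of that coordinate. Then $\phi(e)$ is totally invariant under $g$. Compose $\phi$ with a small rotation of the sphere that takes $\phi(e)$ to $e$, and conjugate $g$ by the same rotation. The new map $g$ is a polynomial, and (a)--(d) persist. This proves (e).
\end{proof}

\end{document}
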